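# The Mariño–Moore–Peradze conjecture without a gluing hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed oriented smooth four-manifold with $b^+>1$ and Seiberg–Witten simple type has superconformal simple type. Earlier general results required $b_1=0$ and were conditional on unproved hypotheses. We replace the gluing theory of $PU(2)$ monopoles by an equivariant degree and a cut-and-paste argument.

## 1. Introduction

Let $X$ be a closed, connected, oriented, smooth four-manifold with $b^+>1$, equipped with a homology orientation. Put
$$\chi_h=\tfrac14(\chi+\sigma),\qquad c_1^2=2\chi+3\sigma,\qquad c=\chi_h-c_1^2 .$$
For a spin$^c$ structure $\mathfrak s$, write $K_{\mathfrak s}=c_1(\mathfrak s)$. The Seiberg–Witten moduli space $M_{\mathfrak s}$ is a closed oriented manifold of dimension $(K_{\mathfrak s}^2-c_1^2)/4$. It lies in the space $\mathcal B_{\mathfrak s}$ of irreducible configurations modulo gauge.

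We say that $X$ has *simple type* if $[M_{\mathfrak s}]=0$ in $H_*(\mathcal B_{\mathfrak s};\mathbb Q)$ whenever $\dim M_{\mathfrak s}>0$. Equivalently, all Seiberg–Witten invariants from positive-dimensional moduli spaces vanish, including those with $H_1$ insertions. For $b_1=0$ this is the definition in [FKLM].

Fix an integral lift $w$ of $w_2(X)$. Put $\varepsilon(\mathfrak s)=(-1)^{(w^2+w\cdot K_{\mathfrak s})/2}$ and
$$\mathbf{SW}_X(h)=\sum_{\mathfrak s:\ K_{\mathfrak s}^2=c_1^2}\varepsilon(\mathfrak s)\,SW_X(\mathfrak s)\,e^{K_{\mathfrak s}\cdot h},\qquad h\in H^2(X;\mathbb R).$$
Mariño, Moore and Peradze [MMP] conjectured that if $X$ has simple type, then this series vanishes to order at least $c-2$ at $h=0$. They called this property *superconformal simple type*.

**Previous results.**

- In [MMP] the property is proved for complex surfaces, and shown to be preserved by blow-ups and several torus surgeries.
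- Feehan, Kronheimer, Leness and Mrowka [FKLM] proved it for $b_1=0$ under two assumptions. One is *abundance*: the orthogonal complement of the basic classes contains a hyperbolic plane. The other is a multiplicity conjecture for $PU(2)$ monopoles.
- Göttsche, Nakajima and Yoshioka [GNY] derived it for $b_1=0$ from a conjectural extension of Mochizuki's formula to smooth four-manifolds.
- Feehan and Leness [FL3, Theorem 1.1] obtained the strongest general result. They proved it for $b_1=0$ without abundance, assuming that their local gluing maps parametrize neighbourhoods of the lower-level Seiberg–Witten strata. I know of no proof of that hypothesis.

We remove all these assumptions, including the restriction on $b_1$.

**Theorem 1.1.** *Let $X$ be a closed, connected, oriented, smooth four-manifold of simple type with $b^+>1$. Then for all $h\in H^2(X;\mathbb R)$,*
$$\sum_{\mathfrak s}\varepsilon(\mathfrak s)\,SW_X(\mathfrak s)\,(K_{\mathfrak s}\cdot h)^k=0\qquad\text{for }0\le k<c-2 .$$

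The next corollary contains the geography bound conjectured by Fintushel and Stern (see [FKLM, FL3]). Its deduction from superconformal simple type follows [MMP].

**Corollary 1.2.** *If moreover $\mathbf{SW}_X\ne0$, then $X$ has at least $\chi_h-c_1^2-1$ basic classes. If it has only one up to sign, then $c_1^2\ge\chi_h-3$.*

*Proof.* On a generic line, a nonzero sum of $r$ exponentials vanishes to order at most $r-1$, by the Vandermonde determinant. ∎

Both statements are sharp for the elliptic surfaces $E(n)$. By Taubes' theorems [T], they apply to every symplectic four-manifold with $b_1=0$ and $b^+>1$.

**Method.** We use the $PU(2)$ monopole cobordism of Pidstrigach and Tyurin [PT], but never parametrize a neighbourhood of a bubbling configuration. The contribution of a Seiberg–Witten solution is defined as an equivariant degree (§§2–4). The main new step is its cut-and-paste invariance (§5), which rests on the fact that $\ell$ bubbles cannot meet all of $\ell+1$ disjoint necks. We then obtain relations from moduli spaces containing no instantons (§6), compute the contributions (§7), and deduce the theorem (§8).

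Several ideas are borrowed. The perturbations are variants of the holonomy perturbations of [D, K]. Deducing universal series from cobordism follows [EGL]. Determining them from K3 surfaces and their blow-ups follows the proof of Lehn's conjecture [V, MOP]. Taking a residue at the superconformal point follows [MMP, GNY].

**Standard results used.**

**(A)** On a four-ball, a connection with small $L^2$ curvature has a Coulomb gauge with the usual elliptic estimates [U1]. A finite-energy $W^{1,2}_{\rm loc}$ connection on a punctured four-ball is gauge equivalent to a $W^{1,2}$ connection on the ball [U2].

**(B)** ([D]; [DK, §§5.4, 7.1].) Consider $U(2)$ bundles with determinant $L$. The determinant line of $d_A^*\oplus d_A^+$ is orientable over the space of connections modulo determinant-one gauge transformations. Any two such bundles differ by grafting bundles over $S^4$ into small balls. Linear excision then identifies their orientations, independently of choices. A homology orientation and the complex structure of $L$ determine an orientation $o(L)$ at $\mathbb C\oplus L$, and hence for all these bundles. For a line bundle $N$,
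$$o(LN^{-2})=(-1)^{c_1(N)^2}o(L).$$

**(C)** ([FS, OS, GS].) We have $SW_X(\bar{\mathfrak s})=(-1)^{\chi_h}SW_X(\mathfrak s)$, so $\mathbf{SW}_X(-h)=(-1)^c\,\mathbf{SW}_X(h)$. Blowing up preserves simple type and multiplies the series by $\pm2\sinh(e\cdot h)$, where $e$ is the exceptional class. The surface $E(n)$, $n\geq2$, has simple type and series $\pm(2\sinh(f\cdot h))^{n-2}$, where $f$ is the fibre class.

## 2. Equations and perturbations

### 2.1. Configurations

A *triple* $(W,\mathfrak s,L)$ consists of a closed oriented four-manifold, possibly disconnected, a spin$^c$ structure, and a Hermitian line bundle. Choose a metric, a spin$^c$ connection on the spinor bundles $S^\pm$, and a connection on $L$.

A *configuration* $\gamma=(A,\Phi,\psi)$ on a $U(2)$ bundle $E$ with $\det E=L$ consists of:

- a $W^{1,8}$ unitary connection $A$ inducing the chosen connection on $L$;
- a section $\Phi\in W^{1,8}(S^+\otimes E)$;
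- a section $\psi\in W^{2,8}(E)$.

Its *charge* is $k=c_2(E)[W]$. Let $\mathcal B$ be the space of configurations of all charges, modulo determinant-one unitary isomorphisms. Let $\mathcal B^*$ be the subset where $(\Phi,\psi)$ does not vanish identically on any component of $W$. Such configurations have no automorphisms, so $\mathcal B^*$ is a Banach manifold.

Define a map with values in $L^8$ by
$$\mathcal F(\gamma)=\big((F_A^+)_0-\mu(\Phi),\ D_A\Phi,\ (\nabla_A^*\nabla_A+1)\psi\big).$$
Here $\mu(\Phi)$ corresponds under Clifford multiplication to the doubly trace-free part of $\Phi\otimes\Phi^*$. The first two components are the $PU(2)$ monopole equations [FL1]. The auxiliary field $\psi$ serves to fix a gauge in §5. Everything in §§2–3 also holds without it.

On $\mathcal B^*$, the map $\mathcal F$ is a Fredholm section of index $2(d+d')$, where
$$d=-p_1-3\chi_h,\qquad d'=\tfrac14(p_1+\Lambda^2-\sigma),\qquad p_1=c_1(L)^2-4k,\qquad \Lambda=K_{\mathfrak s}+c_1(L).\tag{2.1}$$
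Here $2d$ is the index of the anti-self-duality equation. Lowering the charge by one lowers the index of $\mathcal F$ by six.

Scalar multiplication on $(\Phi,\psi)$ defines an action of the circle $\mathbb T=S^1/\{\pm1\}$. A point of $\mathcal B^*$ is fixed exactly when $A$ preserves a splitting $E=N\oplus LN^{-1}$ with $\Phi$ and $\psi$ in the first summand. Elsewhere on $\mathcal B^*$ the action is free.

### 2.2. Compactness

Write $\gamma_i\rightharpoonup\gamma$ if, for some finite set $\Sigma$ and after bundle isomorphisms, all fields converge uniformly on compact subsets of $W\setminus\Sigma$. *Strong* convergence means convergence in the Sobolev norms above.

**Lemma 2.1.** *A bound on $\|\mathcal F(\gamma)\|_{L^8}$ bounds the charge on each component from below. Suppose that $\gamma_i$ has charge $k$ and $\mathcal F(\gamma_i)$ is bounded in $L^8$. Then a subsequence satisfies $\gamma_i\rightharpoonup\gamma$, where $\gamma$ has charge at most $k-|\Sigma|$.*

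*If $\mathcal F(\gamma_i)$ converges in $L^8$ under these isomorphisms, its limit is $\mathcal F(\gamma)$, and the convergence is strong away from $\Sigma$ in suitable gauges. If the $\gamma_i$ are fixed points of $\mathcal B^*$, then $\Sigma=\emptyset$.*

*Proof.* Kato's inequality gives $(\Delta+1)|\psi|\le|\mathcal F(\gamma)|$, which bounds $\|\psi\|_\infty$.

Put $v=|\Phi|$ and test the Weitzenböck formula against $v^{2m}\Phi$. Only the self-dual curvature occurs, and $\mu$ contributes a positive definite quartic term. This gives
$$(m+1)\int v^{2m}|dv|^2+C^{-1}\int v^{2m+4}\le C(m+1)\int\big(1+|\mathcal F(\gamma)|^2\big)\big(1+v^{2m+2}\big),$$
with $C$ independent of $A$ and $m$. The case $m=0$ bounds $\|v\|_{L^4}$. Since $|\mathcal F(\gamma)|^2$ is bounded in $L^4$, Moser iteration bounds $\|v\|_\infty$. Thus $F_A^+$ is bounded in $L^8$. The Chern–Weil formula now bounds the charge from below, and bounds $\|F_A\|_{L^2}$ in terms of the charge.

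The rest is Uhlenbeck's argument, as in [DK, §4.4] and [K]. Let $\Sigma$ be the set where energy concentrates. Away from $\Sigma$, Coulomb gauges and elliptic estimates bound $(A,\Phi)$ in $W^{1,8}$ and $\psi$ in $W^{2,8}$. This gives a limit there. The same estimates, applied to differences, give strong convergence when $\mathcal F(\gamma_i)$ converges.

By (A), the limiting connection extends over $\Sigma$. It is $W^{1,8}$ in Coulomb gauge because its self-dual curvature is in $L^8$. The bounded sections $\Phi,\psi$ solve their equations weakly across $\Sigma$, so they have the required regularity. Since $F^+$ does not concentrate, the energy lost at each point of $\Sigma$ accounts for a positive integer amount of charge.

For fixed points, the curvature consists of closed scalar two-forms. They are bounded in $L^2$ and have self-dual parts bounded in $L^8$. Hence they are bounded in $L^8$, and no energy concentrates. ∎

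The lemma also holds when the metric and background connections vary in a compact smooth family.

### 2.3. Perturbations

All finite-dimensional representations of $\mathbb T$ below are sums of copies of the trivial representation $\mathbb R$ and the weight-one representation $\mathbb C$. Let $U$ be one of them.

A *perturbation* is a gauge-equivariant assignment $p(\gamma,u)$, for $u\in U$, of a section of the target bundle of $\mathcal F$. It is defined in all charges, and satisfies:

1. on each bundle, $p$ is smooth from the $C^0$ topology on configurations to $L^\infty$;
2. $\|p(\gamma,u)\|_\infty$ is bounded when $u$ is bounded;
3. if $\gamma_i\rightharpoonup\gamma$ and $u_i\to u$, then $p(\gamma_i,u_i)\to p(\gamma,u)$ in $L^8$.

By (1), its derivative is compact on the Sobolev spaces. From now on, "equivariant" refers to $\mathbb T$. Let $\mathcal Q$ be a countable product of closed discs in $\mathbb C$. It is compact and metrizable.

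**Lemma 2.2.**

*(a) There is a map $\mathbf o:\mathcal B\to\mathcal Q$ whose coordinates have weight $0$ or $1$, are smooth in the $C^0$ topology, and are continuous under $\rightharpoonup$. It separates each point of $\mathcal B^*$ from every other point of $\mathcal B$. The set $\mathbf o(\mathcal B^*)$ is disjoint from the closure of $\mathbf o(\mathcal B\setminus\mathcal B^*)$.*

*(b) At a given point of $\mathcal B^*\times U$, any bounded section of the target is the value of a perturbation. The perturbation can be chosen equivariant if the point is not fixed, or if both the point and the value are fixed. In the latter case it can be chosen to depend smoothly on a parameter, for a compact smooth family of points and values.*

*Proof.* Take a small ball $B\subset W$ and an isotopy of embeddings $\iota_t:B\to W$ ending at the inclusion. Parallel transport $\psi$, or a component of $\Phi$ in a local frame of $S^+$, along $t\mapsto\iota_t(x)$. Call the resulting section $\tau$ of $E|_B$ a *probe*.

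A probe depends smoothly on $\gamma$ in $C^0$. Almost every one of its paths misses a given finite set, so probes converge almost everywhere under $\rightharpoonup$. If $\gamma\in\mathcal B^*$, then near each point of $W$ some probe is nonzero. Where $\tau\neq0$, there is a unique determinant-one unitary isomorphism $\hat\tau:\mathbb C\oplus L\to E$ taking $(1,0)$ to $\tau/|\tau|$.

(a) For probes $\tau,\tau'$ and smooth test sections $f$, consider
$$\int_B\frac{f\,\langle\tau,\tau'\rangle}{1+|\tau|^2+|\tau'|^2},\qquad \int_B\frac{f\,(\tau\wedge\tau')}{1+|\tau|^2+|\tau'|^2}.$$
These are bounded, have weights $0$ and $1$, and are continuous under $\rightharpoonup$ by dominated convergence. Together they determine all the functions $\langle\tau,\tau'\rangle$ and $\tau\wedge\tau'$.

Suppose they agree on $\gamma\in\mathcal B^*$ and $\gamma'$. The local isomorphisms $\hat\tau(\gamma')\hat\tau(\gamma)^{-1}$ then match all probes, so they patch together. Constant paths show that the resulting isomorphism matches $\Phi$ and $\psi$. Prolonging paths shows that it commutes with parallel transport. Thus $\gamma=\gamma'$.

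Also, if $\gamma\in\mathcal B^*$, then on each component some such integral is nonzero at $\gamma$. That integral vanishes whenever $(\Phi,\psi)$ vanishes on the component. By second countability, countably many integrals suffice for both separation properties.

(b) Let $\beta$ be a smooth function with compact support in $(0,\infty)$. Let $v$ be a bounded section, supported in $B$, of the target bundle for $\mathbb C\oplus L$. Then $\beta(|\tau|)\hat\tau_*v$ is a perturbation. By a partition of unity, finite sums of these realize any value, also in families. At a fixed point with a fixed value, average over $\mathbb T$.

At a non-fixed point $x_0=(\gamma,u)$, some weight-one coordinate $z$ of $(\mathbf o,u)$ is nonzero. Let $t(x)\in\mathbb T$ be the phase of $z(x)/z(x_0)$, and choose $\beta$ with $\beta(|z(x_0)|)=1$. Replace $p(x)$ by $\beta(|z(x)|)\,t(x)\,p(t(x)^{-1}x)$. ∎

We may enlarge the countable family of coordinates whenever convenient.

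## 3. An equivariant degree

A *system* consists of a charge $k$ and equivariant equations
$$\mathcal F(\gamma)=p(\gamma,u),\qquad g(\mathbf o(\gamma),u)=0.\tag{3.1}$$
Here $p$ is a perturbation, and $g:\mathcal Q\times U\to U'$ is a continuous map to a finite-dimensional representation.

For use in §5 we also allow finitely many *neck equations* $f_j(\gamma,u)=0$. Each $f_j$ is a smooth invariant real function depending only on $u$ and on the restriction of $\gamma$ to a compact set $N_j$. The sets $N_j$ are pairwise disjoint.

The *index* of the system is the index of $\mathcal F$ in charge $k$, plus $\dim U-\dim U'$, minus the number of neck equations. We assume that the corresponding determinant line is oriented.

An *ideal solution of depth $i\ge0$* is a solution of (3.1) of charge $k-i$ satisfying all but at most $i$ neck equations. We do not record bubble positions. Each bubble costs at least one unit of charge and lies in at most one $N_j$. Lemma 2.1 therefore gives the following.

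> The depth is bounded. A sequence of ideal solutions of depth $i$, with $u$ bounded, has a subsequence that either converges strongly or converges under $\rightharpoonup$ to an ideal solution of greater depth.

The same holds for solutions of a uniformly convergent sequence of systems. The ideal solutions of depth $i$ are cut out by finitely many problems, each of index at least $5i$ less than the index of the system.

Call a subset of $\mathcal B^*\times U$ a *region* if it is the full preimage in $\mathcal B\times U$ of a compact invariant subset of $\mathcal Q\times U$.

**Lemma 3.1.** *Let $C$ be a region.*

*(a) If the index is at most one, an arbitrarily small change of the equations, not necessarily equivariant, removes all ideal solutions of positive depth from $C$. It also makes the set of depth-zero solutions in $C$ compact and transversely cut out.*

*(b) If the index is at most zero and $C$ contains no fixed ideal solution, an arbitrarily small equivariant change removes all ideal solutions from $C$.*

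*Proof.* First approximate $g$ by an equivariant smooth function of finitely many coordinates. Then use descending induction on the depth.

Suppose $C$ contains no ideal solution of depth greater than $i$. By compactness, this persists under uniformly small changes, and the depth-$i$ solutions in $C$ form a strongly compact set. By Lemma 2.2(b), finitely many changes of the equations span the cokernels along this set. For small coefficients, all depth-$i$ solutions in $C$ remain in the neighbourhood where these changes span. Sard's theorem gives transversality there. If $i>0$, the index is negative and no solutions remain. This proves (a).

In (b), the changes can be chosen equivariant; the device in Lemma 2.2(b) applies to $g$ as well. A transverse solution then lies in a manifold of dimension at most zero with a free circle action, which is impossible. ∎

The proof also works for a one-parameter family, relative to ends at which the conclusion already holds.

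Now suppose the index is zero. Call a set $F\subset\mathcal B^*\times U$ of fixed ideal solutions *isolated* if, in the strong topology, it is compact and is open among all fixed ideal solutions.

Fixed solutions do not bubble. By Lemma 2.2(a), the image of $F$ in $\mathcal Q\times U$ is therefore disjoint from the closure of the image of the other fixed ideal solutions. It is also disjoint from the closure of the image of $(\mathcal B\setminus\mathcal B^*)\times U$. Hence there is a smooth invariant function $r$ of finitely many coordinates such that $r<0$ on $F$, and $\Omega=\{r\le0\}$ is a region containing no other fixed ideal solution.

Apply Lemma 3.1(b) to $\{r=0\}$. Then apply Lemma 3.1(a) to $\Omega$, with a change so small that $\{r=0\}$ still contains no ideal solution. Define $\deg F$ to be the signed number of solutions in $\Omega$.

**Lemma 3.2.** *The integer $\deg F$ is independent of the choices. It is additive in $F$ and vanishes for $F=\emptyset$. It is constant in a one-parameter family of systems, provided the union of the sets $F$ is isolated in the family.*

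*Proof.* Consider a path of equivariant systems with no fixed ideal solution on $\{r=0\}$. Regard the path parameter as a variable and adjoin the equation $r=0$. The resulting system has index zero. By Lemma 3.1(b), we can remove all ideal solutions from $\{r=0\}$ along the path. Lemma 3.1(a) then gives a compact oriented one-dimensional cobordism between the counts at the ends.

This proves homotopy invariance and independence of the small changes. For the other assertions, apply Lemma 3.1(b) to the closure of the difference between $\Omega$ and a smaller region, or to all of $\Omega$ if $F=\emptyset$. ∎

Three operations do not affect the degree, because the same perturbations can be used before and after:

- adjoining a variable $u'$ and the equation $u'=0$, which we call *stabilization*;
- adjoining $\psi$ and the equation $(\nabla_A^*\nabla_A+1)\psi=0$ to a system without $\psi$;
- regarding a neck equation that depends only on $u$ as a component of $g$.

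## 4. The local series of a triple

A *vacuum* is a smooth configuration $\gamma_0\in\mathcal B^*$ on $\mathbb C\oplus L$, with diagonal connection and with $\Phi,\psi$ in the first summand. The space of vacua is connected.

Consider a system of charge $\ell$ and index zero, without neck equations, such that $(\gamma_0,0)$ solves (3.1). Call this solution *nondegenerate* if:

- on the fixed locus, $\mathcal F=p$ is transverse at $(\gamma_0,0)$, and so locally cuts out a disc $D$;
- $g|_D$ is a local diffeomorphism to $(U')^{\mathbb T}$ at $(\gamma_0,0)$.

The linearization at the vacuum splits into a fixed part and a weight-one part. Orient the fixed part so that $(\gamma_0,0)$ counts $+1$. Give the weight-one part its complex orientation. Transfer this orientation to charge $\ell$ by (B), using complex orientations for the Dirac and Laplace operators. We call this the *local orientation*.

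**Lemma 4.1.** *Systems with a nondegenerate vacuum exist for each $\ell\ge0$. In the local orientation, the degree $Z_\ell$ of the vacuum depends only on $\ell$ and the isomorphism class of the triple. The series*
$$Z(W,\mathfrak s,L)=\sum_{\ell\ge0}Z_\ell\,q^\ell$$
*has constant term $1$ and is multiplicative under disjoint union.*

*Proof.* **Existence.** Choose an equivariant $p$ with $p(\gamma_0)=\mathcal F(\gamma_0)$. Add real variables $u_i$ and equivariant terms $u_ip_i$ spanning the cokernel on the fixed locus. Choose a chart on the resulting disc. A compact subdisc embeds in $\mathcal Q\times U$, so Tietze's theorem and averaging extend the chart to an equivariant map $g$. The index is even. Adding copies of $\mathbb C$ to $U$ or $U'$ makes it zero.

**Independence.** Given two systems, stabilize them so that they have the same $U$. Join their geometric data and their vacua by smooth paths, and interpolate their perturbations linearly. By Lemma 2.2(b), we can correct the interpolation, relative to its ends, so that the path of vacua solves $\mathcal F=p_t$.

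Add finitely many terms $u_ip_i$ spanning the fixed cokernels along the path. At the two ends add the equations $u_i=0$, which does not change the degrees. We obtain a smooth family of discs $D_t$, which we may take to have positive dimension.

The two representations $U'$ now have the same dimension and the same fixed dimension. Identify them so that $g_0|_{D_0}$ and $g_1|_{D_1}$ induce the same orientation along the family. Join these maps, near the vacua, by local diffeomorphisms on $D_t$. Extend by Tietze's theorem and averaging to a homotopy $g_t$. The path of vacua is isolated, and the local orientations vary continuously. Lemma 3.2 applies.

**Constant term.** In charge zero, no bubbling occurs near the vacuum. Finite-dimensional reduction gives the degree of an equivariant map from $\mathbb R^a\oplus\mathbb C^b$ to itself. This equals the degree on $\mathbb R^a$, which is $1$.

**Products.** On $W_1\sqcup W_2$, refine the degree by prescribing charges $(\ell_1,\ell_2)$, and admitting only ideal solutions of charge at most $\ell_i$ on $W_i$. Perturbations suitable for the total charge are suitable for every refinement. So the degree is the sum of the refined degrees. A refined degree vanishes if some $\ell_i<0$, since the vacuum is then not an ideal solution.

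The independence argument applies to each refined degree. We may therefore compute it using a product of index-zero systems, perturbed separately. The result is $Z_{\ell_1}(W_1)Z_{\ell_2}(W_2)$. ∎

## 5. Cut-and-paste invariance

**Proposition 5.1.** *Suppose a triple $W$ contains two disjoint copies of a collar $V\times[0,1]$, where $V$ is a closed oriented three-manifold, and that the data $(\mathfrak s,L)$ on them are identified. Let $W'$ be obtained by cutting both collars and regluing crosswise. Then $Z(W)=Z(W')$.*

*Proof.* Both series have constant term $1$. It therefore suffices to show
$$Z_\ell(W\sqcup W)=Z_\ell(W'\sqcup W')$$
for each $\ell$. There are now four collars, and the regluing permutation is $\pi=(12)(34)$. The purpose of doubling is that $\pi\in SO(4)$.

Choose geometric data that agree on the four collars. Use the vacuum $\gamma_0=(A_0,0,(1,0))$, where $A_0$ is trivial on the first summand. Choose disjoint closed intervals $I_0,\dots,I_\ell\subset(0,1)$, and put
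$$N_j=V\times I_j\times\{1,2,3,4\}.$$
Cut each neck $N_j$ at its middle. For $J\subset\{0,\dots,\ell\}$, let $W_J$ be obtained by regluing with $\pi$ for $j\in J$, and with the identity otherwise. Then $W_J\cong W\sqcup W$ if $|J|$ is even, and $W_J\cong W'\sqcup W'$ if $|J|$ is odd. We must prove
$$\sum_J(-1)^{|J|}Z_\ell(W_J)=0.\tag{5.1}$$

**Step 1: an interpolating family.** If $\psi$ is nowhere zero on $N_j$, there is a unique gauge there in which $\psi=(\rho,0)$ with $\rho>0$. The configuration on $N_j$ is then described by
$$\xi=(a,\Phi,\rho-1),\qquad a=A-A_0 .$$
This is a section of a fixed real bundle $\mathcal E\otimes\mathbb R^4$ over $V\times I_j$. The circle acts linearly on $\mathcal E$.

Choose a smooth path $R:\mathbb R\to SO(4)$ equal to $1$ on $(-\infty,-\frac12]$ and to $\pi$ on $[\frac12,\infty)$. For $\theta\in\mathbb R^{\ell+1}$, consider configurations on the cut manifold with the following matching condition at the $j$th cut.

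1. If $|\theta_j|>\frac12$, the bundles and fields are glued in the ordinary way, using the permutation $R(\theta_j)$.
2. If $|\theta_j|\le\frac12$, then $\psi$ is nowhere zero on $N_j$. Moreover the section $\tilde\xi$, equal to $R(\theta_j)\xi$ on the left half and to $\xi$ on the right half, is of class $W^{1,8}$, with last component of class $W^{2,8}$.

Description (2) makes sense for every $\theta_j$, and agrees with (1) when both apply. Its dependence on $\theta_j$ is trivialized by multiplying $\xi$ on the left half by a smooth matrix function. Requiring $(\Phi,\psi)\not\equiv0$ on each piece of the cut manifold, we obtain a smooth family of Banach manifolds. It contains $(\gamma_0,\theta)$ for every $\theta$.

We use the unchanged expression $\mathcal F$ on the cut manifold. Its values lie in $L^8$, so they need no matching condition.

**Step 2: the degree is defined for this family.** Let $\|\xi\|_j$ be the Sobolev norm on the two halves of $N_j$, chosen invariant and with smooth eighth power. Fix $\delta>0$ such that $\|\xi\|_j\le\delta$ implies $|\rho-1|\le\frac12$. We consider only ideal solutions in the closed set
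$$\mathcal R=\big\{|\theta_j|\le3\text{ for all }j,\ \text{ and }\ \|\xi\|_j\le\delta\text{ whenever }|\theta_j|<1\big\}.$$
Section 3 applies provided the depth-zero solutions stay in the interior of $\mathcal R$, which Step 3 will ensure. We check its four ingredients.

*Fredholm property.* On a neck described by (2), the principal part of the linearization is
$$(d^+\dot a,\ D\dot\Phi,\ \Delta\dot\rho,\ \rho\,d^*\dot a).$$
The last two terms come from the $\psi$ equation, using $\mathbb C^2=(\mathbb R\oplus\mathfrak{su}(2))(1,0)$. After dividing the last term by $\rho$, this is the same elliptic operator on all four sheets. It commutes with $R(\theta_j)$, so it is an ordinary elliptic operator in $\tilde\xi$ across the cut. The remaining terms are compact as maps into $L^8$. Patching local parametrices proves the Fredholm property.

We can deform $\xi$ linearly to zero near the cut and then move $\theta_j$ to $-2$. This defines the charge, and shows that the index is the one on the manifolds $W_J$.

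*Compactness.* Given a sequence of ideal solutions in $\mathcal R$, pass to a subsequence such that each $\theta_j$ stays in one of $[-3,-1]$, $(-1,1)$, $[1,3]$. On necks of the middle kind, multiply $\xi$ by a cutoff vanishing near the cut. This gives ordinary configurations on some $W_J$, with $\mathcal F$ bounded in $L^8$. Apply Lemma 2.1 to them.

On those necks the original $\xi$ converges weakly, and retains the bound $\delta$. It converges strongly in the interior by the elliptic estimate for $\tilde\xi$. Thus the compactness statement of §3 holds, with limits in $\mathcal R$.

*Perturbations.* Use $\psi$ itself and the probes whose paths avoid the cuts. Also use probes crossing cuts, multiplied by functions of $\theta$ supported where those cuts are glued by (1). The proof of Lemma 2.2 applies unchanged. At a cut described by (2), the configuration is determined by its restrictions to the two sides, so no crossing probe is needed.

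*Orientation.* Suppose an orientation is given continuously along the vacua $(\gamma_0,\theta)$. Given any configuration, deform $\xi$ linearly to zero near the cuts described by (2). Keeping it zero there, deform the configuration to the vacuum with bundles over $S^4$ grafted into balls away from the necks. This is possible because bundles on each piece are classified by their relative $c_2$. Linear excision gives an orientation at the end of this path, and we transport it back.

The result is independent of the path. Indeed, moving the relevant $\theta_j$ to $-2$ carries the whole construction continuously to an ordinary manifold $W_J$, where independence is (B). We obtain a continuous orientation of the family. On each $W_J$, it is the orientation induced from the vacuum.

**Step 3: the cobordism.** Apply the existence argument of Lemma 4.1 simultaneously for all $\theta\in[-3,3]^{\ell+1}$. The resulting family of discs is trivial, since the cube is contractible. We obtain equations (3.1), depending on $\theta$, for which $(\gamma_0,0)$ is nondegenerate for every $\theta$. For fixed $\theta$, their index in charge $\ell$ is zero. Use the local orientations.

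Choose a smooth function $e_j$ of $\|\xi\|_j^8$ with values in $[0,4]$, equal to $0$ at $\xi=0$ and to $4$ when $\|\xi\|_j\ge\delta$. Extend it by $4$ to configurations for which $\psi$ has a zero on $N_j$. It is smooth and invariant.

Now regard $\theta$ as a variable and impose the neck equations
$$\theta_j^2=\lambda+e_j,\qquad j=0,\dots,\ell,\tag{5.2}$$
where $\lambda\in[-2,2]$. This is a family of systems of index zero.

A solution of (5.2) has $|\theta_j|<3$. If $|\theta_j|\le1$, then $e_j\le3$, so $\|\xi\|_j<\delta$. Hence depth-zero solutions lie in the interior of $\mathcal R$, even after small changes of the equations.

Let $F_\lambda$ be the set of ideal solutions with $(\gamma,u)=(\gamma_0,0)$. These sets are isolated in the family, so $\deg F_{-2}=\deg F_2$.

The vacuum has depth $\ell$, so it must satisfy at least one of the $\ell+1$ equations (5.2). All $e_j$ vanish at the vacuum. Therefore $F_{-2}=\emptyset$, and the degree is zero.

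At $\lambda=2$, deform (5.2) through $\theta_j^2=2+te_j$ to $\theta_j^2=2$. Depth-zero solutions again stay in the interior of $\mathcal R$. At the end, the degree is a sum over the points $\theta_j=\pm\sqrt2$. The point with positive coordinates indexed by $J$ contributes $Z_\ell(W_J)\prod_j\operatorname{sign}\theta_j$. This proves (5.1). ∎

**Corollary 5.2.** *Put $K=K_{\mathfrak s}$ and $\Lambda=K+c_1(L)$. Then $\log Z(W,\mathfrak s,L)$ is a linear combination of $\chi$, $\sigma$, $K^2$, $K\cdot\Lambda$ and $\Lambda^2$, with universal coefficients in $q\mathbb Q[[q]]$.*

*Proof.* Put $\varphi=\log Z$, which is additive under disjoint union. Consider a bordism of triples from $W$ to $W'$ with one handle, of index $i$. We claim that $a_i=\varphi(W')-\varphi(W)$ depends only on $i$.

For $i=0,5$ it is $\pm\varphi(S^4)$. Otherwise write $W=C\cup H$ and $W'=C\cup H'$, where $\bar H\cup H'=S^4$ is the boundary of the handle. Proposition 5.1 gives
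$$\varphi(W)+\varphi(S^4)=\varphi(W')+\varphi(\bar H\cup H).$$
The data on $\bar H\cup H$ are induced from the contractible handle, so they depend only on $i$. This proves the claim.

A cancelling pair of handles gives $a_i+a_{i+1}=0$. An $i$-handle changes the Euler characteristic of the boundary by $2(-1)^i$. Hence $\varphi-a_0\chi/2$ defines a homomorphism on $\Omega_4^{\mathrm{Spin}^c}(\mathbb{CP}^\infty)$. Rationally, this group is detected by $\sigma$, $K^2$, $K\cdot\Lambda$ and $\Lambda^2$. ∎

Put $n=2\chi_h+\Lambda^2/2$. For triples with $K^2=c_1^2$, the corollary takes the form
$$Z=S^n\,G^c\,H^{\chi_h}\,(Y/q)^{K\cdot\Lambda/2},\tag{5.3}$$
where $S$, $G$, $H$ and $Y/q$ are universal elements of $1+q\mathbb Q[[q]]$.

## 6. The global relation

Call $\Lambda\in H^2(X;\mathbb Z)$ *admissible* if $\Lambda-K_{\mathfrak s}$ is non-torsion for every spin$^c$ structure $\mathfrak s$. Write $[q^\ell]$ for the coefficient of $q^\ell$.

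**Proposition 6.1.** *Let $X$ be as in Theorem 1.1, with $\chi_h\in\mathbb Z$, and let $\Lambda$ be admissible. Suppose that $\ell\in\frac12\Lambda^2+\mathbb Z$ and $n=2\chi_h+\Lambda^2/2$ satisfy*
$$2\ell+\tfrac c2<n<3\ell+c .\tag{6.1}$$
*Then*
$$[q^\ell]\ S^nG^cH^{\chi_h}\sum_{\mathfrak s}\varepsilon(\mathfrak s)\,SW_X(\mathfrak s)\,Y^{K_{\mathfrak s}\cdot\Lambda/2}=0.\tag{6.2}$$

*Proof.* **Step 1: the system.** Choose a spin$^c$ structure $\mathfrak s_0$, a line bundle $L$ with $c_1(L)=\Lambda-K_{\mathfrak s_0}$, and the charge for which $p_1=c_1^2+\Lambda^2-4\ell$. This charge is an integer, because $K_{\mathfrak s_0}$ is characteristic and $c_1^2\equiv\sigma\pmod 8$. By (2.1) and (6.1),
$$d=4\ell+c-2n<0,\qquad b:=d+d'=3\ell+c-n>0 .$$
We work without $\psi$.

Since $\Lambda$ is admissible and $b^+>0$, a generic metric admits no reducible projectively anti-self-dual connection in any charge. We next remove the irreducible ones in the given charge and below.

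For an irreducible connection, near any point there are two families of loops whose holonomies, normalized to lie in $SU(2)$, have independent trace-free parts. These define a local frame of $\mathfrak{su}(E)$. Use such frames in place of $\hat\tau$ in Lemma 2.2(b), cutting off where the two parts become dependent. The resulting perturbations of the curvature equation depend only on $A$ and vanish near reducible connections. They span the cokernel at each irreducible connection.

Since $d<0$, the induction of Lemma 3.1 gives such a perturbation $p^0$ for which $\mathcal F=p^0$ has no ideal solution with $\Phi=0$.

Take $U=0$, $U'=\mathbb C^b$ and $g=0$. This system has index zero, and all its ideal solutions lie in $\mathcal B^*$. We can therefore choose $\Omega$ to contain all of them in its interior. Replacing $g$ by a small nonzero constant removes every solution. So **the set of all fixed ideal solutions has degree zero.**

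A splitting $E=N\oplus LN^{-1}$ reduces the equations to perturbed Seiberg–Witten equations for $\mathfrak s=\mathfrak s_0\otimes N$; see [FL2]. The fixed ideal solutions thus form a finite union of moduli spaces $M_{\mathfrak s}$. The depth of $M_{\mathfrak s}$ is $((\Lambda-K_{\mathfrak s})^2-p_1)/4$, and $M_{\mathfrak s}$ occurs when this is nonnegative.

For a generic background spin$^c$ connection, all these spaces are regular. Indeed, varying that connection forces the spinor component of a cokernel element to vanish where $\Phi\neq0$. This set is dense by unique continuation. Varying $\Phi$ then forces the two-form component to vanish. The choice of this connection does not affect the equations with $\Phi=0$.

**Step 2: zero-dimensional moduli spaces.** Here the depth is $\ell-K_{\mathfrak s}\cdot\Lambda/2$. Tensor $E$ by $N^{-1}$ and adjoin $\psi=0$. Each point of $M_{\mathfrak s}$ becomes a nondegenerate vacuum for the triple $(X,\mathfrak s,LN^{-2})$.

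Its local orientation differs from the one defined by $o(LN^{-2})$ by its Seiberg–Witten sign. By (B), passing to $o(L)$ contributes $(-1)^{c_1(N)^2}$. Since
$$c_1(N)^2\equiv \tfrac12\,w\cdot(K_{\mathfrak s}-K_{\mathfrak s_0})\pmod 2,$$
we obtain, up to a sign independent of $\mathfrak s$,
$$\deg M_{\mathfrak s}=\varepsilon(\mathfrak s)\,SW_X(\mathfrak s)\,Z_{\ell-K_{\mathfrak s}\cdot\Lambda/2}(X,\mathfrak s,LN^{-2}).$$
By (5.3), these terms sum to the left side of (6.2).

**Step 3: positive-dimensional moduli spaces.** Let $M=M_{\mathfrak s}$ have positive dimension. It remains to show that $\deg M=0$. We first make $M$ rationally null-homologous in a finite-dimensional enlargement of the moduli space.

By simple type, $M$ bounds rationally in a finite complex mapping to $\mathcal B_{\mathfrak s}$. Thickening this complex and smoothing gives an open set $O$ in a Euclidean space, and smooth maps
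$$j:M\to O,\qquad \Gamma:O\to\mathcal B_{\mathfrak s},$$
with $\Gamma j$ the inclusion and $j_*[M]=0$. We may take the values of $\Gamma$ to be smooth configurations. Choose a compact set $O'\subset O$ containing $j(M)$ and a rational chain bounding it.

By Lemma 2.2(b), there are equivariant perturbations $p_z$, smoothly parametrized by the Euclidean space, with $p_z(\Gamma(z))=\mathcal F(\Gamma(z))$ for $z\in O'$. Consider
$$\mathcal F(\gamma)=p^0(\gamma)+t\,p_z(\gamma)+\sum_i v_i\,p_i(\gamma),\qquad u=(t,z,v)\in\mathbb R^a .\tag{6.3}$$
For $\gamma\in M$, $s\in[0,1]$ and $z\in O'$, the following points $(\gamma,t,z,v)$ solve it:
$$(\gamma,0,sj(\gamma),0),\qquad(\gamma,s,j(\gamma),0),\qquad(\Gamma(z),1,z,0).$$
They form a compact set in which $M\times\{0\}$ bounds rationally. Choose the equivariant $p_i$ to span the fixed cokernels along this set.

The regular fixed solutions of (6.3) belonging to $\mathfrak s$ form an oriented manifold $D$. On it, $M$ is the transverse zero set of $u$. Choose a compact codimension-zero submanifold $D_0\subset D$ containing the above compact set in its interior. The map
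$$u:(D_0,\partial D_0)\to(\mathbb R^a,\mathbb R^a\setminus0)$$
defines a stable cohomotopy class. Its image in rational cohomology is Poincaré dual to $[M]=0$. By Serre's theorem, stable cohomotopy and cohomology agree rationally for finite complexes. Hence this class is killed by some integer $\nu>0$.

Take $m$ large, and a map $\kappa:\mathbb R^m\to\mathbb R^m$ with exactly $\nu$ zeros, all nondegenerate, positive, and inside a ball $B^m$. The restriction of $u\times\kappa$ to $\partial(D_0\times B^m)$ extends to a nowhere-zero map on $D_0\times B^m$. Indeed, for large $m$ the obstruction is the stable class above multiplied by $\nu$.

Now take the system (6.3) with $g=(u,\kappa,0)$. By stabilization and additivity, its fixed ideal solutions in $D_0\times B^m$ have degree $\nu\deg M$. Extend the nowhere-zero map to an equivariant $g'$ by Tietze's theorem and averaging.

The linear homotopy from $g$ to $g'$ has no zeros on $\partial(D_0\times B^m)$. Its fixed ideal solutions in $D_0\times B^m$ therefore form an isolated set, which is empty at the end. Thus $\nu\deg M=0$. ∎

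## 7. The universal series

**Proposition 7.1.** *Define $y=q+O(q^2)$ by $q=y(1-2y)^2$. Then*
$$S=1-2y,\qquad G^{-2}=(1-2y)(1-6y),\qquad H=1,\qquad Y+Y^{-1}=y^{-1}-4 .$$

*Proof.* First apply (6.2) to the K3 surface, which has $c=\chi_h=2$. Primitive classes are admissible and realize every even square. With $C=G^2H^2$, we obtain
$$[q^\ell]\,CS^n=0\qquad\text{for }2\ell+2\le n\le3\ell+1.\tag{7.1}$$
The left side is $C_\ell+nS_\ell$ plus an expression in lower coefficients. There is one equation for $\ell=1$, and there are at least two for each $\ell\ge2$. So $C$ and $S$ are determined by $\alpha=-S_1$.

The solution is
$$q=y(1-\alpha y)^2,\qquad S=1-\alpha y,\qquad C^{-1}=(1-\alpha y)(1-3\alpha y).\tag{7.2}$$
Indeed, these series satisfy $C\,dq/q=S^{-2}dy/y$. Hence
$$[q^\ell]\,CS^n=[y^\ell](1-\alpha y)^{n-2\ell-2},$$
which vanishes in the range (7.1).

Next consider $K3\#\overline{\mathbb{CP}}{}^2$ and $E(3)$. Both have $c=3$ and two basic classes $\pm K$, whose coefficients in the series are $\pm1$ with opposite signs. Put $m=K\cdot\Lambda$. We use three cases.

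- On $K3\#\overline{\mathbb{CP}}{}^2$, where $\chi_h=2$, take $m=1$ or $m=2$. Let $\Lambda=\Lambda_0-me$, with $\Lambda_0$ primitive in the K3 lattice.
- On $E(3)$, where $\chi_h=3$, take $m=1$. Let $\Lambda$ be the class of a section plus a class orthogonal to the section and the fibre. This orthogonal complement is even, unimodular and indefinite.

In each case $\Lambda$ is admissible, and $\Lambda^2$ can be any integer congruent to $m$ modulo $2$. For each integer $l\ge1$, the values $\ell=l-m/2$ and $n=2l+2-m^2/2$ satisfy (6.1). Relation (6.2) becomes
$$[q^l]\,CS^{2l+2}B=0,\qquad B=C^{-1}S^{-m^2/2}G^3H^{\chi_h}q^{m/2}\big(Y^{-m/2}-Y^{m/2}\big).$$
The series $B$ has constant term $1$. By (7.1), the same equations hold with $B$ replaced by $1$. Induction on $l$ gives $B=1$.

Comparing the two cases with $m=1$ gives $H=1$, so $C=G^2$. Using (7.2), the cases $m=1$ and $m=2$ now read
$$\big(Y^{-1/2}-Y^{1/2}\big)^2=\frac{1-3\alpha y}{y},\qquad \big(Y^{-1}-Y\big)^2=\frac{(1-\alpha y)(1-3\alpha y)}{y^2}.$$
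Dividing gives $(Y^{-1/2}+Y^{1/2})^2=(1-\alpha y)/y$. Subtracting the first identity gives $4=2\alpha$. Thus $\alpha=2$, and all four formulas follow. ∎

## 8. Proof of Theorem 1.1

We may assume $\mathbf{SW}_X\neq0$, so that $\chi_h$ is an integer. By (C), blowing up increases both $c$ and the order of vanishing by one. After one or two blow-ups, we may therefore assume that $c$ is even and the intersection form is odd. Then $\mathbf{SW}_X$ is an even function, and $\Lambda=2h$ is admissible for every integral class $h$.

**Step 1: moving the residue.** Put
$$P_h=\sum_{\mathfrak s}\varepsilon(\mathfrak s)\,SW_X(\mathfrak s)\,Y^{K_{\mathfrak s}\cdot h},\qquad n=2\chi_h+2h^2 .$$
The Laurent polynomial $P_h$ is invariant under $Y\mapsto Y^{-1}$. By Proposition 7.1, it is a polynomial in $y^{-1}$. For integral $\ell$, the left side of (6.2) is the residue at $y=0$ of the rational differential
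$$\eta=q^{-\ell}S^nG^cP_h\,\frac{dq}q=y^{-\ell-1}(1-2y)^{n-2\ell-c/2-1}(1-6y)^{1-c/2}P_h\,dy .$$
The first inequality in (6.1) makes $\eta$ regular at $y=\frac12$. The second makes it regular at infinity. By the residue theorem,
$$\operatorname{Res}_{y=1/6}\eta=0\qquad\text{whenever (6.1) holds.}\tag{8.1}$$

**Step 2: local coordinates.** Near $y=\frac16$, write $Y=e^\tau$ and $x=\tau^2$. Put
$$v=y^{-1}-6=2\cosh\tau-2=x+\tfrac1{12}x^2+O(x^3).$$
Then $x$ is a local coordinate, $P_h=\mathbf{SW}_X(\tau h)$, and
$$q=\frac{(4+v)^2}{(6+v)^3},\qquad S=\frac{4+v}{6+v},\qquad G^{-2}=\frac{v(4+v)}{(6+v)^2}.$$
Let $q_*,S_*$ be the values at $v=0$. Expanding gives
$$\log\frac q{q_*}=-\frac{v^2}{48}+\frac{5v^3}{864}+O(v^4),\qquad \log\frac S{S_*}=\frac x{12}+O(x^2),\qquad G^{-2}=\frac x9\big(1+O(x^2)\big).$$
So there is a local coordinate $\zeta$ with
$$q=q_*e^{-\zeta^2/48},\qquad x=\zeta\big(1+\tfrac1{18}\zeta+O(\zeta^2)\big).$$
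Define
$$\Theta(\zeta,h)=(S/S_*)^{2\chi_h+2h^2}\,(G^2/9)^{c/2}\,\mathbf{SW}_X(\tau h).$$
This is a Laurent series in $\zeta$ whose coefficients are polynomials in $h$. Equation (8.1) says that
$$\operatorname{Res}_{\zeta=0}\ e^{\ell\zeta^2/48}\,\Theta(\zeta,h)\,\zeta\,d\zeta=0.\tag{8.2}$$

The left side of (8.2) is a polynomial in $(\ell,h)$. For fixed $h$, condition (6.1) allows all integers $\ell$ in an interval of length $n/6+c/12$. So the polynomial vanishes identically in $\ell$ for every integral $h$ with $h^2$ sufficiently large. Such classes are Zariski dense, since $b^+>0$. Thus (8.2) holds identically. Expanding in $\ell$, we find:
$$\text{the coefficients of }\zeta^{-2},\zeta^{-4},\zeta^{-6},\dots\text{ in }\Theta\text{ vanish.}\tag{8.3}$$

**Step 3: the order of vanishing.** Write $\mathbf{SW}_X=T_k+T_{k+2}+\cdots$ as a sum of homogeneous polynomials, with $T_k\ne0$. Suppose that $k<c-2$. Then $m=(c-k)/2$ is an integer and $m\ge2$. The expansions above give
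$$\Theta=\zeta^{-m}T_k+\zeta^{1-m}\Big[\Big(\frac{\chi_h}6-\frac m{18}\Big)T_k+\frac{h^2}6T_k+T_{k+2}\Big]+O(\zeta^{2-m}).$$
By (8.3), $m$ is odd. Hence $m-1$ is even and positive, and the bracket vanishes. Its parts of degrees $k$ and $k+2$ in $h$ give
$$m=3\chi_h,\qquad T_{k+2}=-\tfrac16h^2\,T_k.\tag{8.4}$$

Let $\Box$ be the Laplacian of the intersection form, so that $\Box e^{K\cdot h}=K^2e^{K\cdot h}$. Every class in the series has square $c_1^2$, so $\Box\,\mathbf{SW}_X=c_1^2\,\mathbf{SW}_X$. Therefore
$$\Box T_k=0,\qquad\Box T_{k+2}=c_1^2\,T_k,\qquad\Box(h^2T_k)=(2b_2+4k)T_k .$$
Applying $\Box$ to the second identity in (8.4) gives
$$3c_1^2+b_2+2k=0.$$
The first identity in (8.4) gives $k=c-6\chi_h=-5\chi_h-c_1^2$. Also $b_2=12\chi_h-c_1^2-2+2b_1$. Substituting,
$$0=2\chi_h-2+2b_1=b^++b_1-1 .$$
This contradicts $b^+>1$. Hence $k\ge c-2$. ∎
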